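\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\newcommand{\g}{\mathfrak g}
\newcommand{\frk}{\mathfrak k}
\newcommand{\frt}{\mathfrak t}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\cY}{Y^{\vee}}
\newcommand{\aW}{W^{\mathrm{aff}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ka}{\kappa}
\newcommand{\vep}{\varepsilon}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}[1]{\medskip\noindent\textbf{#1.}\ }
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

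\title{Reshetikhin--Turaev invariants of Seifert and graph manifolds\\ for all simple Lie algebras, and counterexamples to\\ the asymptotic expansion conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simple Lie algebra, the Reshetikhin--Turaev invariants of a graph manifold have a full asymptotic expansion in half-integer powers of the level and powers of its logarithm. The phases are Chern--Simons invariants of flat connections for the compact group. There are no logarithms for Seifert manifolds whose base has even Euler characteristic, or for negative definite plumbings, so the asymptotic expansion conjecture holds for these. In general logarithms do occur, and the conjecture is false for every simple Lie algebra. For $\slt$ it fails for the flat Hantzsche--Wendt manifold, for an integral homology sphere, and for infinitely many closed hyperbolic manifolds.
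\end{abstract}

\section{Introduction}

Witten \cite{Wi1} used the Chern--Simons path integral to attach a number to a $3$--manifold $M$, a compact simply connected simple Lie group $G$ and a level. (All $3$--manifolds are closed, connected and oriented.) The rigorous counterpart is the invariant $\tau_\ka(M)$ of Reshetikhin and Turaev \cite{RT,Tu}, which depends on the complexified Lie algebra $\g$ and the shifted level $\ka$. Formal stationary phase suggests that for large $\ka$ it is a sum of oscillations $e^{2\pi i\ka\theta}$, with $\theta$ running through the Chern--Simons invariants of flat $G$ connections, each multiplied by a series in fractional powers of $1/\ka$. This is Andersen's asymptotic expansion conjecture (AEC), Conjecture~\ref{AEC} below.

For general $\g$, Hansen and Takata \cite{HT} calculated the invariants of all Seifert manifolds and obtained the expansion for lens spaces, extending work of Jeffrey \cite{Je}. Andersen \cite{An} proved the AEC for finite order mapping tori.

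More is known for $\slt$. Building on Rozansky \cite{Ro}, Hansen \cite{H2} proved the AEC for Seifert manifolds with orientable base of positive genus or non-orientable base of even genus; see also \cite{LR,Ch}. He left two cases open. For base $S^2$ and at least four exceptional fibers, his formula contains phases which are not Chern--Simons invariants, and he conjectured that these terms vanish. For non-orientable bases of odd genus he treated only $\R P^2$ with at most one exceptional fiber. Andersen, Han, Li, Misteg\aa rd, Sauzin and Sun \cite{A+} proved the AEC for Seifert fibered integral homology spheres. Murakami \cite{Mu} obtained an expansion for negative definite plumbing trees, with phases in an explicit finite set of rational numbers.

We prove three things. Firstly, for all $\g$ and all graph manifolds, $\tau_\ka(M)$ has a full expansion in the functions $e^{2\pi i\ka\theta}\ka^{-n/2}\log^j\ka$, and each $\theta$ that occurs is the Chern--Simons invariant of a flat $G$ connection (Theorem~\ref{graph}).

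Secondly, there are no logarithms if $M$ is a negative definite plumbing, with any genera and cycles, or a Seifert manifold whose base has even Euler characteristic (Theorems~\ref{graph} and~\ref{Seifert}). So the AEC holds for these manifolds and all $\g$. This covers every Seifert manifold with orientable base and every link of a normal surface singularity, and it settles Hansen's conjecture.

Thirdly, the AEC is false for every $\g$ (Theorem~\ref{allg}). For $\slt$ it fails for Seifert manifolds over each surface of odd Euler characteristic (Theorem~\ref{odd}), so the parity hypothesis above cannot be dropped. The simplest example is the flat Hantzsche--Wendt manifold, for which
\begin{equation}\label{HW}
\tau_\ka(M)=(-1)^\ka\sqrt{\frac2\ka}\sum_{\substack{0<a<\ka\\ a\ \mathrm{odd}}}\cot\frac{\pi a}{2\ka}
=(-1)^\ka\frac{\sqrt{2\ka}}{\pi}\log\ka+O(\sqrt\ka).
\end{equation}
For $\slt$ it also fails for infinitely many hyperbolic manifolds (Theorem~\ref{hyp}) and for an integral homology sphere (Theorem~\ref{ZHS}).

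Logarithms are familiar from degenerate oscillatory integrals. They are allowed for in the expansions of Andersen and Petersen \cite{AP} and in the conjectures of Garoufalidis \cite{Ga}, but we know of no earlier proof that they occur in $\tau_\ka(M)$. The introductions of \cite{HT,H2} report an announced proof of the AEC for $SU(n)$ and all $M$; our examples show that this statement needs modification.

Poisson summation was brought to this problem by Jeffrey and Rozansky. To identify the phases we combine it with the character sum of Frobenius that underlies Witten's volume formula \cite{Wi2}, and with a cut-and-paste calculation in the manner of Kirk and Klassen \cite{KK}.

Section~\ref{s2} fixes notation and collects the analytic tools. Section~\ref{s3} describes graph manifolds and flat connections on them. Section~\ref{s4} derives the expansion for graph manifolds, and Section~\ref{s5} treats Seifert manifolds. Section~\ref{s6} contains the remaining counterexamples. An appendix proves Proposition~\ref{sums}, from which the existence of all our expansions follows.

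\section{Notation and asymptotic expansions}\label{s2}

Put $\e(x)=\exp(2\pi ix)$. As in \cite{HT}, $l$ is the rank of $\g$, $\Delta_+$ the set of positive roots, $\rho$ their half sum, and $W$ the Weyl group. Long roots have length $\sqrt2$, and the weight lattice $X$ is dual to the coroot lattice $\cY$. Let $N=|\Delta_+|$. We identify the real span of the roots with the Lie algebra $\frt$ of a maximal torus of $G$, so that $\ker\exp=\cY$, and we extend $\la\cdot,\cdot\ra$ invariantly to the Lie algebra $\frk$ of $G$.

The group $\aW=W\ltimes\cY$ has the closed alcove $C$ as fundamental domain. The Weyl denominator
\[
\delta(x)=\sum_{w\in W}\det(w)\,\e(\la w\rho,x\ra)=\prod_{\alpha\in\Delta_+}2i\sin\pi\la\alpha,x\ra
\]
is anti-invariant under $\aW$, and $x$ is \emph{regular} if $\delta(x)\ne0$. For $\lambda,\mu$ in $I=X\cap\operatorname{int}(\ka C)$ put
\[
s_{\lambda\mu}=\frac{(-i)^N}{\ka^{l/2}\operatorname{vol}(\cY)}\sum_{w\in W}\det(w)\,\e\Big(\frac{\la w\lambda,\mu\ra}{\ka}\Big),
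\qquad T_\lambda=\e\Big(\frac{|\lambda|^2-|\rho|^2}{2\ka}\Big).
\]
Our $\tau_\ka$ is the invariant $\tau^{\g}_{m\ka}$ of \cite{HT}, so $\tau_\ka(S^3)=s_{\rho\rho}\asymp\ka^{-\dim G/2}$. For $A\in\Omega^1(M,\frk)$ let
\[
\CS(A)=-\frac12\int_M\Big(\la A\wedge dA\ra+\frac13\la A\wedge[A\wedge A]\ra\Big)\in\R/\Z .
\]
For $SU(n)$ this is $\frac1{8\pi^2}\int\tr(A\wedge dA+\frac23A^3)$. Let $\CS(M)$ be the finite set of its values on flat connections.

\begin{conj}[AEC, as formulated in \cite{A+}]\label{AEC}
There are Puiseux series $W_\theta$ such that $\tau_\ka(M)\sim\sum_{\theta\in\CS(M)}\e(\ka\theta)W_\theta(1/\ka)$ as $\ka\to\infty$.
\end{conj}

The version in \cite[Conjecture 5.4]{HT} prescribes more about the shape of $W_\theta$. Our positive results concern Conjecture~\ref{AEC}; our counterexamples contradict both versions.

We say that $f$ has an \emph{expansion} if, in the sense of Poincar\'e,
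\[
f(\ka)\sim\sum_{\theta}\sum_{j=0}^{J}\sum_{n\ge n_0}c_{\theta,j,n}\,\e(\ka\theta)\,\ka^{-n/2}\log^j\ka ,
\]
where $\theta$ runs through a finite set of \emph{phases}. The expansion is \emph{pure} if $J=0$. An \emph{elementary factor} is a function $c\,\ka^{n/2}\e(c'/\ka)$ with $c\ne0$, $n\in\Z$ and $c'\in\R$. Multiplication by such a factor does not affect the existence, phases or purity of an expansion. The expansions will come from the following result, proved in the appendix.

\begin{prop}\label{sums}
Let $U\subset\frt^n$ be a subspace spanned by the lattice $\Lambda=U\cap X^n$, on which no $\delta(x_j)$ vanishes identically. Let $q$ be a polynomial of degree at most $2$ on $U$ with rational coefficients with respect to $\Lambda$. Let $\varphi\in C_c^\infty(U)$ and $k_j\in\Z$. Then
\[
{\sum_{x\in\ka^{-1}\Lambda}}'\ \varphi(x)\prod_{j=1}^n\delta(x_j)^{k_j}\,\e(\ka q(x))
\]
has an expansion with rational phases. It is pure if the quadratic part of $q$ is definite or zero. Here and below, a prime restricts the sum to points with all $x_j$ regular.
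\end{prop}

To locate the phases we average over the level. A sequence $f$ is \emph{silent} at $\theta\in\R/\Z$ if
\[
\sum_\ka\eta(\ka/R)\,\e(-\ka\theta)f(\ka)=O(R^{-\infty})\quad(R\to\infty)\qquad\text{for all }\eta\in C_c^\infty(0,\infty).
\]
Such sequences form a vector space. It contains the rapidly decreasing sequences and is stable under multiplication by powers of $\ka$. By Poisson summation,
\begin{equation}\label{avg}
\sum_\ka\eta(\ka/R)\,\e(\ka u)=O(R^{-\infty})\quad\text{uniformly for $u$ bounded away from }\Z .
\end{equation}

\begin{lem}\label{silent}
If $f$ has an expansion and is silent at $\theta$, then all terms with phase $\theta$ vanish. In particular, expansions are unique.
\end{lem}

\begin{proof}
Terms with other phases are silent at $\theta$, by (\ref{avg}) and $\log\ka=\log R+\log(\ka/R)$. If $c\,\e(\ka\theta)\ka^a\log^j\ka$ were the largest nonzero term with phase $\theta$, the average would be $c\,R^{a+1}\log^jR\,\big(\int\eta(u)u^adu+o(1)\big)$, which does not decrease rapidly.
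\end{proof}

\begin{lem}\label{obstruct}
Suppose that $f=P+r$ on the multiples of a fixed integer, where $P$ is a polynomial, $\ka^{-d}|r|\to\infty$, and $\ka^{-d-\vep}r\to0$ for all $\vep>0$. Then $f$ is not asymptotic to a finite sum $\sum_\theta\e(\ka\theta)W_\theta(1/\ka)$ with Puiseux series $W_\theta$, whatever the real numbers $\theta$.
\end{lem}

\begin{proof}
Otherwise $r\sim\sum_at_a(\ka)\ka^a$ on this progression, with trigonometric polynomials $t_a$, not all zero there. A nonzero one has positive mean square. So $0<\limsup\ka^{-a}|r|<\infty$ for the largest $a$ that occurs. This is impossible both for $a\le d$ and for $a>d$.
\end{proof}

\section{Graph manifolds}\label{s3}

A graph manifold is obtained by gluing solid tori and copies of (pair of pants)$\,\times S^1$ along their boundaries. Every Seifert manifold is one. For a non-orientable base, note that the twisted circle bundle over the M\"obius band also fibers over a disc with two exceptional fibers.

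Let $\Gamma$ be a connected graph without loops or multiple edges, with vertex set $V$. Each vertex $v$ has a degree $d_v$, a genus $g_v\ge0$ and an Euler number $n_v\in\Z$. Let $M(\Gamma)$ be the boundary of the corresponding plumbing of disc bundles, with all intersections positive \cite{Ne}. It is a \emph{negative definite plumbing} if the intersection matrix is negative definite.

Call $\Gamma$ \emph{standard} if all $g_v=0$, all $d_v\le3$, and the vertices of degree $3$, the \emph{nodes}, have $n_v=0$ and are pairwise non-adjacent. Every graph manifold is $M(\Gamma)$ for a standard $\Gamma$. Indeed, take a node for each pair of pants and a leaf for each solid torus. Each gluing map is realized by a chain of at least two bivalent vertices, because every element of $SL(2,\Z)$ is a word $ST^{m_1}S\cdots T^{m_t}S$ with $t\ge2$ in the usual generators.

Let $w=(w_{vu})$ assign elements of $W$ to the oriented edges, with $w_{uv}=w_{vu}^{-1}$. Put
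\[
Q_w(x)=\frac12\sum_vn_v|x_v|^2+\sum_{\text{edges }vu}\la x_v,w_{vu}x_u\ra,\qquad x\in\frt^V .
\]

\rk{Flat connections}
For $p\in\frt$ let $\frk_p\supset\frt$ be the subalgebra fixed by $\Ad(\exp p)$. Its roots are the $\alpha$ with $\la\alpha,p\ra\in\Z$. Let $W_p$ be its Weyl group and $\cY_p$ the lattice spanned by its coroots. The stabilizer of $p$ in $\aW$ consists of the maps $x\mapsto p+w(x-p)$ with $w\in W_p$.

Let $H_p$ be the simply connected group with Lie algebra $\frk_p$. It is the product of the center $\mathfrak z$ of $\frk_p$ and a compact semisimple group $H_p'$. Its exponential map $\exp_p$ has kernel $\cY_p$ on $\frt$ and sends $\cY$ into the center. For $\nu\in\cY$ put
\[
\Omega_p^\nu=\{y\in\frt^3\mid \exp_p\nu\text{ is a product of $H_p$--conjugates of }\exp_py_1,\ \exp_py_2,\ \exp_py_3\}.
\]
These sets are closed. As $\nu$ runs through $\cY/\cY_p$ they form a locally finite family: the $\mathfrak z$--component of $\nu$ equals that of $y_1+y_2+y_3$, and $\cY/\cY_p\to\mathfrak z$ has discrete image and finite kernel.

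Let $\Gamma$ be standard, $p\in\frt^V$ and $\nu\in(\cY)^V$. Write $y_{vu}=w_{vu}p_u$. We call $(p,w,\nu)$ \emph{admissible} if
\[
(y_{vu})_{u\sim v}\in\Omega_{p_v}^{\nu_v}\ \text{ at each node},\qquad n_vp_v+\sum_{u\sim v}y_{vu}=\nu_v\ \text{ at each other vertex}.
\]

\begin{lem}\label{flat}
If $(p,w,\nu)$ is admissible, then $Q_w(p)-\sum_v\la\nu_v,p_v\ra\in\CS(M(\Gamma))$.
\end{lem}

\begin{proof}
Let $\Sigma_v$ be a sphere with $d_v+1$ discs removed. Denote the boundaries of these discs by $m_{v0}$ and $m_{vu}$, $u\sim v$, and the fiber of $\Sigma_v\times S^1$ by $f_v$. The same letters denote coordinates in $\R/\Z$. We obtain $M(\Gamma)$ from the pieces $\Sigma_v\times S^1$ by identifying $(m_{vu},f_v)$ with $(f_u,m_{uv})$ and attaching solid tori with meridians $m_{v0}-n_vf_v$.

A flat connection has $\CS(A)=\frac1{12}\int\la A\wedge[A\wedge A]\ra$. On a product with coordinate $f$, where $A=B'+\xi\,df$, the integrand is
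\begin{equation}\label{density}
\tfrac14\la\xi,[B'\wedge B']\ra\wedge df .
\end{equation}

Put $y_{v0}=n_vp_v-\nu_v$. There is a flat $\frk_{p_v}$--valued form $B$ on $\Sigma_v$ which equals $y_{vi}\,dm_{vi}$ near each boundary circle. Away from the nodes, take a closed $\frt$--valued form with these periods. At a node, admissibility gives a flat $H_{p_v}$--bundle with these boundary holonomies, and the boundary trivializations extend because $H_{p_v}$ is simply connected. On $\Sigma_v\times S^1$ put
\[
A=\Ad(\exp(-f_vp_v))B+p_v\,df_v .
\]
This is periodic in $f_v$, and flat because it is locally a gauge transform of $B$. By (\ref{density}) and Stokes' theorem it contributes
\[
-\frac12\int_{\Sigma_v}\la p_v,dB\ra=\frac12\Big\la p_v,\ n_vp_v-\nu_v+\sum_{u\sim v}y_{vu}\Big\ra .
\]

On the boundary of the attached solid torus $D^2\times S^1$ we have $A=-\nu_v\,d\mu+p_v\,df$, where $\mu$ is the coordinate along $\partial D^2$. As $G$ is simply connected, there is a map $k\colon D^2\to G$ equal to $\exp(-\mu\nu_v)$ near $\partial D^2$. Extend $A$ by $k^{-1}dk+\Ad(k^{-1})p_v\,df$. The form $\vartheta=dk\,k^{-1}$ satisfies $d\vartheta=\frac12[\vartheta\wedge\vartheta]$, so the contribution is $\frac12\int\la p_v,d\vartheta\ra=-\frac12\la p_v,\nu_v\ra$.

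On the two sides of the torus of an edge, $A$ is a constant $\frt$--valued form, and the two forms differ by $w_{vu}$. Interpolate in a collar by a path of constant gauge transformations. By (\ref{density}) the collar contributes nothing. Adding the contributions proves the lemma.
\end{proof}

\section{The RT--invariants of graph manifolds}\label{s4}

\begin{thm}\label{graph}
Let $\g$ be any complex simple Lie algebra and $M$ any graph manifold. Then $\tau_\ka(M)$ has an expansion whose phases are rational and belong to $\CS(M)$. If $M$ is a negative definite plumbing, the expansion is pure, and Conjecture~\ref{AEC} holds for $M$.
\end{thm}

\rk{Existence of the expansion}
The gluing rules of the TQFT give the well-known formula
\begin{equation}\label{plumb}
\tau_\ka(M(\Gamma))=\omega_\ka\sum_{\lambda\in I^V}\prod_vT_{\lambda_v}^{n_v}\,s_{\rho\lambda_v}^{\,2-2g_v-d_v}\prod_{\text{edges }vu}s_{\lambda_v\lambda_u},
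\end{equation}
where $\omega_\ka$, a fixed power of the framing anomaly, is an elementary factor of modulus one \cite[Chap.~IV and Sect.~X.9]{Tu}. Up to an elementary factor, $\tau_\ka(M(\Gamma))$ is therefore $Z_\ka=\sum_{x\in\ka^{-1}I^V}F_\ka(x)$, where
\[
F_\ka(x)=\prod_v\delta(x_v)^{2-2g_v-d_v}\sum_w\Big(\prod_{\text{edges}}\det w_{vu}\Big)\e(\ka Q_w(x)).
\]
On the regular points of $\ka^{-1}X^V$, the function $F_\ka$ is invariant under $(\aW)^V$. Put $Z_\ka(\varphi)=\sum'_{x\in\ka^{-1}X^V}\varphi(x)F_\ka(x)$. Then
\begin{equation}\label{unfold}
Z_\ka=Z_\ka(\varphi)\qquad\text{if }\varphi\in C_c^\infty(\frt^V)\text{ and }\sum_{\gamma\in(\aW)^V}\varphi\circ\gamma=1 .
\end{equation}
By Proposition~\ref{sums}, $Z_\ka$ has an expansion with rational phases. If the intersection matrix $(b_{uv})$ is negative definite, then $2Q_w(x)\le\sum b_{uv}|x_u||x_v|$. Every $Q_w$ is then negative definite, and the expansion is pure.

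\rk{Identification of the phases}
For $p\in\frt$ put
\[
\pi_p(b)=\prod_{\alpha\in\Delta_+,\ \la\alpha,p\ra\in\Z}\la\alpha,b\ra,\qquad
A_b(y)=\sum_{w\in W_p}\det(w)\,\e(\la wb,y\ra).
\]
Consider the distribution on $\frt^3$ given by
\[
D_{p,\ka}(y)=\sum_{b\in X-\ka p,\ \pi_p(b)\ne0}\frac{A_b(y_1)A_b(y_2)A_b(y_3)}{\pi_p(b)} .
\]

\begin{lem}\label{support}
There are distributions $D_p^\nu$, independent of $\ka$ and supported in $\Omega_p^\nu$, such that
\[
D_{p,\ka}=\sum_{\nu\in\cY/\cY_p}\e(-\ka\la p,\nu\ra)\,D_p^\nu .
\]
\end{lem}

\begin{proof}
The group $L=\{b\in\frt\mid\la b,\cY_p\ra\subset\Z\}$ is $\mathfrak z\oplus X'$, where $X'$ is the weight lattice of $H_p'$. It contains $X$ and $p$, and the dual group of $L/X$ is $\cY/\cY_p$. Define $D$ like $D_{p,\ka}$, with the sum replaced by the Haar integral over $\{b\in L\mid\pi_p(b)\ne0\}$. For $\nu\in\cY$ we have $A_b(y-\nu)=\e(-\la b,\nu\ra)A_b(y)$. Poisson summation on $L$ therefore gives the stated formula, with $D_p^\nu(y)$ a constant multiple of $D(y_1-\nu,y_2,y_3)$. Since $\exp_p\nu$ is central, it remains to show that $D$ is supported in $\Omega_p^0$.

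The integral over $\mathfrak z$ is a Dirac distribution in the $\mathfrak z$--component of $y_1+y_2+y_3$. The sum over $X'$ is a distribution $D'$ on the cube of the maximal torus of $H'_p$. Let $A_{\rho'}$ be the Weyl denominator of $H_p'$. Given test functions $f_1,f_2,f_3$ on that torus, write the anti-invariant part of $f_i$ as $\overline{A_{\rho'}}\,h_i$. Then $h_i$ is an $L^2$ class function on $H_p'$, supported on the conjugates of $\operatorname{supp}f_i$. By Weyl's character, dimension and integration formulas, $\la D',f_1\otimes f_2\otimes f_3\ra$ is a constant multiple of
\[
\sum_{\chi\ \text{irreducible}}\frac1{\chi(1)}\prod_{i=1}^3\int_{H_p'}h_i\chi=(h_1*h_2*h_3)(1).
\]
This vanishes unless $1$ is a product of conjugates of points in the three supports.
\end{proof}

By Lemma~\ref{silent}, the next result completes the proof of Theorem~\ref{graph}.

\begin{prop}\label{phases}
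If $\Gamma$ is standard, then $Z_\ka$ is silent at every $\theta\notin\CS(M(\Gamma))$.
\end{prop}

\begin{proof}
Fix $\theta$. It suffices to prove the following local statement. Each $p\in C^V$ has an $\vep>0$ such that $Z_\ka(\varphi)$ is silent at $\theta$ whenever $\varphi$ is smooth, supported in the $\vep$--ball about $p$, and invariant under the stabilizer of $p$ in $(\aW)^V$. Indeed, cover $C^V$ by the positivity sets of finitely many radial bump functions $\beta_j\ge0$ supported in such balls. The functions $\beta_j/\sum_{k,\gamma}\beta_k\circ\gamma$ are of this kind, and their sum satisfies (\ref{unfold}).

Let $V''$ be the set of nodes and $V'=V\setminus V''$, and write $p=(p'',p')$. The constants in $O(\vep)$ below do not depend on $\vep$ or $\ka$.

\emph{Step 1: separating the nodes.}
Write $z=(x_u)_{u\in V'}$. The regularity condition on $z$ can be dropped. For $u\in V'$ the exponent of $\delta(x_u)$ is non-negative, and $F_\ka$ vanishes at singular $x_u$ by anti-invariance.

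At a node $v$ put $b_v=\ka(x_v-p_v)\in X-\ka p_v$. For small $\vep$, the quotient $\pi_{p_v}(x_v-p_v)/\delta(x_v)$ is smooth on the ball and invariant under the stabilizer. Since $w'p_v-p_v\in\cY$ for $w'\in W_{p_v}$, and $\ka z_u\in X$, the factor of an edge $vu$ is
\[
\sum_{w\in W}\det(w)\e(\ka\la x_v,wz_u\ra)=\frac1{|W_{p_v}|}\sum_{w\in W}\det(w)\,\e(\ka\la p_v,wz_u\ra)\,A_{b_v}(wz_u).
\]
Hence $Z_\ka(\varphi)$ is a power of $\ka$ times a linear combination, over $w$, of the sums
\begin{equation}\label{local}
\sum_{z\in\ka^{-1}X^{V'}}\e(\ka Q_w(p'',z))\sum_b\psi(b/\ka,z)\prod_{v\in V''}\frac{\prod_{u\sim v}A_{b_v}(w_{vu}z_u)}{\pi_{p_v}(b_v)} .
\end{equation}
Here $\psi$ is smooth, supported within $\vep$ of $(0,p')$, and invariant under $W_{p_v}$ in the variable of each node $v$.

\emph{Step 2: the inner sum as a convolution.}
Let $E=(\frt^3)^{V''}$, let $y(z)=(w_{vu}z_u)\in E$, and let $D_\ka=\bigotimes_vD_{p_v,\ka}$. Define $\Psi(\xi,z)$ on $E\times\frt^{V'}$ as follows. Evaluate $\psi$ on the first of the three components of $\xi$ at each node. Then multiply by cutoffs in the other two, equal to $1$ on the $\vep$--ball and supported in the $2\vep$--ball. We have $\Psi(\xi,z)=\psi(b/\ka,z)$ whenever all $\xi_{vu}\in W_{p_v}b_v/\ka$. By Fourier inversion, the inner sum in (\ref{local}) is
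\[
\ka^{\dim E}\Big\la D_\ka(y),\ \int_E\Psi(\xi,z)\,\e(\ka\la\xi,y(z)-y\ra)\,d\xi\Big\ra .
\]

The $D_\ka$ are exponential series with uniformly bounded coefficients and frequencies in translates of one lattice. They thus form a bounded set of tempered distributions. For $|y-y(z)|\ge\vep$, the test function and its derivatives decrease faster than any power of $\ka|y-y(z)|$. With total error $O(\ka^{-\infty})$ we may therefore multiply $D_\ka$ by a fixed cutoff $\zeta(y)$ supported within $O(\vep)$ of $y(p')$.

For small $\vep$, Lemma~\ref{support} and local finiteness give
\[
\zeta D_\ka=\sum_{\nu''}\e(-\ka\la p'',\nu''\ra)\,\zeta D^{\nu''},\qquad D^{\nu''}=\bigotimes_vD_{p_v}^{\nu_v},
\]
where the sum is finite and contains only those $\nu''$ with $y(p')\in\prod_v\Omega_{p_v}^{\nu_v}$.

\emph{Step 3: Poisson summation in $z$.}
Up to $O(\ka^{-\infty})$, a constant and a power of $\ka$, the sum (\ref{local}) now equals
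\[
\sum_{\nu''}\ \sum_{\nu'\in(\cY)^{V'}}\Big\la\zeta D^{\nu''}(y),\ \iint\Psi(\xi,z)\,\e(\ka\Phi)\,d\xi\,dz\Big\ra,
\]
where
\[
\Phi=Q_w(p'',z)-\la\nu',z\ra-\la\nu'',p''\ra+\la\xi,y(z)-y\ra .
\]
On the support of $\Psi$, the gradient of $\Phi$ in $z_u$ is
\[
n_up_u+\sum_{v\sim u}w_{uv}p_v-\nu_u+O(\vep).
\]
Take $\vep$ small and integrate by parts in $z$. The $\nu'$ with $n_up_u+\sum_vw_{uv}p_v\ne\nu_u$ for some $u$ then contribute $O(\ka^{-\infty})$ in total, together with all derivatives in $y$.

At most one $\nu'$ remains, and for it $(p,w,\nu)$ is admissible. On the supports we have $\Phi=Q_w(p)-\la\nu,p\ra+O(\vep)$. By Lemma~\ref{flat}, $\Phi-\theta$ is bounded away from $\Z$ if $\vep$ is small. The distribution $\zeta D^{\nu''}$ has compact support and does not depend on $\ka$, and each derivative in $y$ only produces a factor linear in $\ka\xi$. So (\ref{avg}) shows that the remaining terms are silent at $\theta$.
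\end{proof}

\section{The case of Seifert manifolds}\label{s5}

Let $M=(\epsilon;g\,|\,b;(\alpha_1,\beta_1),\dots,(\alpha_n,\beta_n))$ in the notation of \cite{HT}. The base has Euler characteristic $\chi=2-2g$ if $\epsilon=\mathrm o$ and $\chi=2-g$ if $\epsilon=\mathrm n$. The Euler number is $E=-b-\sum\beta_j/\alpha_j$. Let $\sigma$ be the identity if $\epsilon=\mathrm o$, and the duality $-w_0$ if $\epsilon=\mathrm n$. By \cite[Theorem 4.3]{HT}, $\tau_\ka(M)$ is an elementary factor times
\begin{equation}\label{HTsum}
\sum_{\lambda\in I,\ \sigma\lambda=\lambda}\vep_\lambda^{\,\chi}\ \delta(\lambda/\ka)^{\chi-n}\,\e\Big(\frac{-b|\lambda|^2}{2\ka}\Big)\prod_{j=1}^nN_j(\lambda).
\end{equation}
Here $\vep_\lambda=\pm1$ is the Frobenius--Schur sign, and with $\beta_j\beta_j^*\equiv1\pmod{\alpha_j}$,
\[
N_j(\lambda)=\sum_{w\in W}\sum_{\nu\in\cY/\alpha_j\cY}\det(w)\,
\e\Big(-\frac{\beta_j|\lambda|^2+2\la\lambda,\ka\nu+w\rho\ra}{2\alpha_j\ka}-\frac{\beta_j^*(\ka|\nu|^2+2\la w\rho,\nu\ra)}{2\alpha_j}\Big).
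\]

\begin{thm}\label{Seifert}
Conjecture~\ref{AEC} holds for every complex simple Lie algebra and every Seifert manifold whose base has even Euler characteristic. The $W_\theta$ are Laurent series in $\ka^{-1/2}$.
\end{thm}

\begin{proof}
Each $N_j$ is anti-invariant under $W$, as one sees by substituting in $w$ and $\nu$. It is invariant under $\ka\cY$ by \cite[Lemma 4.5]{HT}. As $\chi$ is even, the signs $\vep_\lambda$ disappear, and the summand of (\ref{HTsum}) is an $\aW$--invariant function of the regular point $x=\lambda/\ka$.

Let $U$ be the fixed space of $\sigma$; it contains $\rho$. The map $\sigma$ preserves $C$ and normalizes $\aW$. Let $W^\sigma$ be its centralizer in $\aW$. If a regular point of $U$ lies in $\gamma C$, then it also lies in $\sigma\gamma\sigma^{-1}C$, so $\gamma\in W^\sigma$. Thus $W^\sigma$ acts on $U$ with fundamental domain $C\cap U$.

Choose $\varphi\in C_c^\infty(U)$ with $\sum_{\gamma\in W^\sigma}\varphi\circ\gamma=1$. As in (\ref{unfold}), we may insert $\varphi(x)$ in (\ref{HTsum}) and sum over all regular $x\in\ka^{-1}(X\cap U)$. Expand the $N_j$ and absorb the factors $\e(-\la x,w\rho\ra/\alpha_j)$ into $\varphi$. We get finitely many sums as in Proposition~\ref{sums}, all with quadratic part $E|x|^2/2$. This is definite or zero, so $\tau_\ka(M)$ has a pure expansion. By uniqueness it is the expansion of Theorem~\ref{graph}, whose phases lie in $\CS(M)$.
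\end{proof}

\rk{Bases of odd Euler characteristic}
For the rest of this section let $\g=\slt$. Write $\lambda=a\rho$ with $0<a<\ka$. Then
\[
s_{ab}=\sqrt{\frac2\ka}\sin\frac{\pi ab}\ka,\qquad T_a=\e\Big(\frac{a^2-1}{4\ka}\Big),\qquad\vep_a=(-1)^{a-1};
\]
for the last sign see \cite[Sect.~8]{H1}. We use van der Corput's estimate \cite[Theorem 5.9]{Ti}: for fixed $E\ne0$ and small $u>0$, the sum of $\e(Eua^2+ya)$ over an interval of length $O(1/u)$ is $O(u^{-1/2})$, uniformly in $y$.

\begin{lem}\label{harm}
Let $\varphi\in C_c^\infty(\R)$, let $E\ne0$, and let $c$ be a periodic function on $\Z$ with mean $\bar c$. As $u\to0_+$,
\[
\sum_{a\ge1}\frac{c(a)}a\,\varphi(ua)\,\e(Eua^2)=\frac{\bar c\,\varphi(0)}2\log\frac1u+O(1).
\]
\end{lem}

\begin{proof}
For $a\le u^{-1/2}$ we have $\varphi(ua)\e(Eua^2)=\varphi(0)+O(ua^2)$, and these terms give the right-hand side. For $a>u^{-1/2}$ the function $\varphi(ua)/a$ has total variation $O(u^{1/2})$. So the remaining terms sum to $O(1)$ by partial summation and van der Corput's estimate.
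\end{proof}

\begin{lem}\label{sigma}
Let $m=2k+1\ge1$ and let $E$ be an odd integer. There is a polynomial $P$ such that, for $4\mid\ka$,
\[
\Sigma_{m,E}:=\sum_{a=1}^{\ka-1}\frac{\e(Ea^2/4\ka)}{\sin^m(\pi a/\ka)}=P(\ka)+\frac{(\pi iE/2)^k}{2\pi^mk!}\,\ka^{k+1}\log\ka+O(\ka^{k+1}).
\]
For $k=0$ one can take $P=0$.
\end{lem}

\begin{proof}
Choose $\varphi\in C_c^\infty(-1,1)$ with $x^{-m}\varphi(x)+(1-x)^{-m}\varphi(1-x)=\sin^{-m}\pi x$ on $(0,1)$. Then $\varphi(0)=\pi^{-m}$. Replacing $a$ by $\ka-a$ multiplies $\e(Ea^2/4\ka)$ by $(-1)^a$. So $\Sigma_{m,E}=\ka^mL(1/\ka)$, where
\[
L(u)=\sum_{a\ge1}\frac{1+(-1)^a}{a^m}\,\varphi(ua)\,\e(Eua^2/4).
\]
Differentiate $k$ times in $u$. The part in which all derivatives fall on the exponential is covered by Lemma~\ref{harm}, and the other summands are $O(a^{-2})$. Hence $L^{(k)}(u)=\frac12\pi^{-m}(\pi iE/2)^k\log(1/u)+O(1)$. Now integrate $k$ times.
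\end{proof}

\begin{thm}\label{odd}
For $\slt$, Conjecture~\ref{AEC} fails for the Hantzsche--Wendt manifold $(\mathrm n;1\,|\,{-1};(2,1),(2,1))$. It also fails for each circle bundle $(\mathrm n;g\,|\,b)$ with $g\ge3$ and $b$ both odd.
\end{thm}

\begin{proof}
For the first manifold $E=0$. Apart from its Gaussian factor, each $N_j$ is $-2i\sin(\pi a/2\ka)(1-(-1)^{\ka+a})$, and the Gaussian factors in (\ref{HTsum}) cancel. With the constant from \cite[Theorem 4.3]{HT} we get
\[
\tau_\ka(M)=-\frac{1}{4\sqrt{2\ka}}\sum_{\substack{0<a<\ka\\ \ka-a\ \mathrm{odd}}}(-1)^{a-1}\,\frac{-16\sin^2(\pi a/2\ka)}{\sin(\pi a/\ka)} .
\]
Replacing $a$ by $\ka-a$ gives the first equality in (\ref{HW}). The second follows from $\cot x=1/x+O(1)$ on $(0,\pi/2]$.

For the circle bundles and $4\mid\ka$, the same substitution turns (\ref{HTsum}) into a nonzero constant times $\Sigma_{g-2,-b}$, to which Lemma~\ref{sigma} applies. In both cases Lemma~\ref{obstruct} finishes the proof.
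\end{proof}

\section{Further counterexamples}\label{s6}

\rk{An example for every Lie algebra}
Let $M_0=M(\Gamma)$, where $\Gamma$ is a single edge whose two vertices have genus $1$ and Euler number $0$. Thus $M_0$ consists of two copies of (punctured torus)$\,\times S^1$, glued by exchanging fiber and boundary circle.

\begin{thm}\label{allg}
Let $\g$ be any complex simple Lie algebra and put $d=l+\frac12\dim G$. There are $c_1,c_2>0$ such that, for large $\ka$,
\[
c_1\ka^d\log\ka\le|\tau_\ka(M_0)|\le c_2\ka^d\log^{2l}\ka .
\]
In particular, Conjecture~\ref{AEC} is false for $\g$.
\end{thm}

\begin{proof}
Let $\mathcal N_\lambda=(\mathcal N_{\lambda\mu}^\nu)$ be the fusion matrix of $\lambda$. It is non-negative, and by Verlinde's formula its eigenvalues are the numbers $s_{\lambda\mu}/s_{\rho\mu}$. By (\ref{plumb}),
\[
|\tau_\ka(M_0)|=\sum_{\lambda,\mu\in I}\frac{s_{\lambda\mu}}{s_{\rho\lambda}s_{\rho\mu}}=\sum_{\lambda\in I}\frac{\tr\mathcal N_\lambda}{s_{\rho\lambda}},
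\]
and the last sum has non-negative terms.

\emph{Lower bound.}
Let $V_\lambda$ be the $\g$--module of highest weight $\lambda-\rho$, with weight multiplicities $m_\lambda$. The Kac--Walton formula reads $\mathcal N_{\lambda\mu}^\nu=\sum_{\gamma\in W\ltimes\ka\cY}\det(\gamma)\,m_\lambda(\gamma\nu-\mu)$. Let $\mu/\ka$ lie in a fixed closed ball inside $\operatorname{int}C$, and let $|\lambda|\le c\ka$ with $c$ small. Then $\mathcal N_{\lambda\mu}^\mu=m_\lambda(0)$. Hence $\tr\mathcal N_\lambda\gg\ka^lm_\lambda(0)$.

If $\lambda-\rho$ is in the root lattice, then $m_\lambda(0)$ is the largest multiplicity. There are $O(|\lambda|^l)$ weights, so $m_\lambda(0)\gg|\lambda|^{-l}\dim V_\lambda$. Also $s_{\rho\lambda}/s_{\rho\rho}\le\dim V_\lambda$, since this quotient is a value of the character of $V_\lambda$ on $G$. Summing over these $\lambda$ gives
\[
|\tau_\ka(M_0)|\gg s_{\rho\rho}^{-1}\,\ka^l\sum_\lambda|\lambda|^{-l}\gg\ka^d\log\ka .
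\]

\emph{Upper bound.}
We have $|s_{\lambda\mu}|\ll\ka^{-l/2}$. The Perron--Frobenius theorem gives $|s_{\lambda\mu}|\le s_{\rho\lambda}s_{\rho\mu}/s_{\rho\rho}$. Let $h=2N/l$ be the Coxeter number, and take the geometric mean of these bounds with weights $2/h$ and $1-2/h$. Since $s_{\rho\lambda}\asymp\ka^{-l/2}|\delta(\lambda/\ka)|$ and $s_{\rho\rho}\asymp\ka^{-l/2-N}$, we obtain
\begin{equation}\label{upper}
|\tau_\ka(M_0)|\ll s_{\rho\rho}^{-1}\,\ka^{-l}\Big(\sum_{\lambda\in I}|\delta(\lambda/\ka)|^{-2/h}\Big)^2 .
\end{equation}

Let $a_0,\dots,a_l$ be the simple affine roots, viewed as functions $C\to[0,1]$. The null root, the constant $1$, has height $h$. So for $x\in\operatorname{int}C$ and $t<1/h$, the set $J_t=\{i\mid a_i(x)<t\}$ is a proper subset of the affine Dynkin diagram. Each of its components has Coxeter number at most $h$: subtracting its highest root from the null root leaves a positive root. Hence $J_t$ spans at most $h|J_t|/2$ positive roots.

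For $\alpha\in\Delta_+$, both $\la\alpha,x\ra$ and $1-\la\alpha,x\ra$ are positive affine roots. A positive affine root with value below $t$ is supported in $J_t$. Thus at most $h|J_t|/2$ of the numbers $\operatorname{dist}(\la\alpha,x\ra,\Z)$ are below $t$. Integrating against $dt/t$ gives
\[
|\delta(x)|^{2/h}\gg a_0(x)\cdots a_l(x).
\]
At $x=\lambda/\ka$, one of the $a_i$ is at least $1/h$. The other $l$ lie in $\frac1{6\ka}\Z_{>0}$ and determine $\lambda$. So the sum in (\ref{upper}) is $O(\ka^l\log^l\ka)$, which proves the upper bound. The last assertion follows from Lemma~\ref{obstruct}.
\end{proof}

\rk{Hyperbolic manifolds}
From now on $\g=\slt$, and $[a]=s_{1a}/s_{11}$. We recall three facts about Turaev's shadows. Let $P$ be a closed special polyhedron. Three wings meet along each edge. At each vertex there are six wings, one for each pair of the four half-edges, and complementary pairs give \emph{opposite} wings. Label each face $f$ by a gleam $\gl(f)\in\frac12\Z$, which is to be an integer precisely when the other two wings along $\partial f$ form an annulus. These data determine a $3$--manifold $M$.

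(i) $M$ is a Dehn filling of a finite volume hyperbolic manifold which depends only on $P$ and has one cusp for each face. Different gleams give different slopes \cite[Sect.~3, Proposition 3.33]{CT}.

(ii) Turaev's shadow formula \cite{Tu,Ca} gives
\[
|\tau_\ka(M)|=s_{11}^{\chi(P)}\,\Big|\sum_{a}\prod_f(-1)^{a_f-1}[a_f]\;\e\Big(\gl(f)\Big(\frac{a_f-1}2-\frac{a_f^2-1}{4\ka}\Big)\Big)\frac{\prod_v\mathrm{Tet}_v}{\prod_e\Theta_e}\Big| .
\]
The sum is over colorings of the faces by $1,\dots,\ka-1$ such that the three colors at each edge satisfy the strict triangle inequalities and have odd sum less than $2\ka$. The numbers $\mathrm{Tet}_v$ and $\Theta_e$ are the Kauffman brackets of the colored tetrahedron and theta graph.

(iii) If opposite wings at $v$ have colors $a$ and $b$, then
\[
|\mathrm{Tet}_v|\prod_{e}|\Theta_e|^{-1/2}\le([a][b])^{-1/2},
\]
the product being over the four half-edges at $v$. Indeed, the ratio of the two sides is the modulus of an entry of the unitary matrix of $6j$--symbols.

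\begin{thm}\label{hyp}
There are infinitely many closed hyperbolic $3$--manifolds $M$ such that $|\tau_\ka(M)|\asymp\ka^{9/2}\log\ka$ for large $\ka$ divisible by $4$. Conjecture~\ref{AEC} fails for each of them.
\end{thm}

\begin{proof}
Let $F=\#^3\R P^2$, and let $\Gamma_F\subset F$ be dual to a one-vertex triangulation. This trivalent graph has four vertices and six edges, and its complement is a disc $f_1$. Join its four vertices to one new vertex. To build a special polyhedron with this singular graph we must match the wings at the two ends of each edge. Along $\Gamma_F$, match the two wings lying in $F$ as they are matched in $F$. Along the four new edges, choose the matchings to minimize the number of faces.

If two wings along a new edge belonged to different faces, exchanging them would merge these faces. So each new edge meets only one face. Any two new edges share a wing, and every face other than $f_1$ runs along a new edge. Hence the polyhedron $P$ has just one further face $f_2$, and $\chi(P)=5-10+2=-3$.

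Along $\partial f_1$, one of the other two wings always belongs to $f_1$ and the other to $f_2$, so they form an annulus. We may therefore take $\gl(f_1)$ to be an odd integer. By (i) and Thurston's Dehn surgery theorem \cite{Th}, large gleams give infinitely many closed hyperbolic manifolds.

Color $f_1$ by $a$ and $f_2$ by $b$. The new edges force $b$ to be odd and less than $2\ka/3$. If $b=1$, the four vertices and six edges of $\Gamma_F$ have $\mathrm{Tet}=\Theta=(-1)^{a-1}[a]$, and the other brackets are $1$. By Lemma~\ref{sigma}, the sum in (ii) over the colorings with $b=1$ has modulus
\[
\sin(\pi/\ka)\,|\Sigma_{1,-\gl(f_1)}|=\tfrac12\log\ka+O(1).
\]

At each vertex of $\Gamma_F$ a wing of color $a$ is opposite to one of color $b$. At the new vertex all wings have color $b$. By (iii), the term $(a,b)$ has modulus at most
\[
[a][b]\cdot([a][b])^{-2}\cdot[b]^{-1}=[a]^{-1}[b]^{-2}.
\]
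Now $\sum_a[a]^{-1}=2\log\ka+O(1)$. Since $[b]\gg b$ for $b<2\ka/3$, dominated convergence shows that the sum of $[b]^{-2}$ over odd $b$ with $3\le b<2\ka/3$ tends to $\pi^2/8-1$. So the terms with $b\ge3$ contribute at most $(\pi^2/4-2+o(1))\log\ka$ in modulus. As $\pi^2/4-2<0.47<\frac12$, the modulus of the whole sum is $\asymp\log\ka$. Finally $s_{11}^{-3}\asymp\ka^{9/2}$, and Lemma~\ref{obstruct} applies.
\end{proof}

\rk{An integral homology sphere}
Let $K_\pm$ be the core of the solid torus in $(\mp1)$--surgery on the right-handed trefoil. It is a knot in a homology sphere. Let $M_1$ be the splice of $K_+\#K_-$ with the positive torus knot $T(5,7)$. Then $M_1$ is a graph manifold and an integral homology sphere.

\begin{thm}\label{ZHS}
There is $c>0$ such that $|\tau_\ka(M_1)|=c\,\ka^{3/2}\log\ka+O(\ka^{3/2})$ for $840\mid\ka$. Hence Conjecture~\ref{AEC} fails for $M_1$.
\end{thm}

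We need a formula for torus knots, a finite form of the series in \cite{GM}. Put $t^x=\e(x/4\ka)$ and $D=pq$. Let $\xi=\xi_{p,q}$ be the even $2D$--periodic function equal to $1$ at $D\pm(p+q)$, to $-1$ at $D\pm(p-q)$, and to $0$ elsewhere. It is supported on odd integers not divisible by $D$. Put
\[
R_{p,q}(a)=\frac{\xi(a)\,t^{a^2/D}}{1-\e(a/D)},
\]
interpreted as $0$ when $\xi(a)=0$.

\begin{lem}\label{torus}
Let $D\mid\ka$. The invariant of $S^3$ containing the $0$--framed knot $T(p,q)$ with color $n$ is $\sum_{0<a<\ka}s_{na}R_{p,q}(a)$, up to a factor of modulus one independent of $n$.
\end{lem}

\begin{proof}
By Morton's formula \cite{Mo}, this invariant is $u(n)/(i\sqrt{2\ka})$, where
\[
u(n)=t^{-D(n^2-1)}\sum_{|j|<n,\ j\equiv n-1\ (2)}t^{Dj^2}\big(t^{2(p+q)j+2}-t^{2(p-q)j-2}\big).
\]
Substituting $a=Dn-|Dj+p\pm q|$ gives $u(n)=t^\gamma\sum_{0<a<Dn}\xi(a)t^{a^2/D-2an}$, with $\gamma=D-(p^2+q^2)/D$.

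Write $R=R_{p,q}$. We have $R(a+2\ka)=\e(a/D)R(a)$ and $R(2\ka-a)=-R(a)$. By the first identity the summand is $B(a)-B(a+2\ka)$, where $B(a)=R(a)t^{-2an}$. So the sum equals
\[
\sum_{0<a<2\ka}B(a)-t^{-Dn^2}\sum_{0<k<2\ka}\frac{\xi(Dn+k)\,t^{k^2/D}}{1-\e(k/D)} .
\]
The last summand changes sign under $k\mapsto2\ka-k$, so the second sum vanishes. The first is $-2i\sum_{0<a<\ka}R(a)\sin(\pi an/\ka)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ZHS}]
We ignore factors of modulus one that do not depend on the colors. The invariants of the $0$--framed knot $K_\pm$ form the vector $T^{\mp1}sT^{\mp1}sR_{2,3}$, by Lemma~\ref{torus} and the surgery formula. By the modular relations this is $f_\pm=sT^{\pm1}R_{2,3}$. Connected sum multiplies the invariants and divides by $s_{1a}$, and splicing pairs two vectors by means of $s$. Therefore
\begin{equation}\label{splice}
|\tau_\ka(M_1)|=\sqrt{\frac\ka2}\ \Big|\sum_{0<a<\ka}\frac{f_+(a)f_-(a)R_{5,7}(a)}{\sin(\pi a/\ka)}\Big| .
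\end{equation}

The function $\xi_{2,3}$ is the primitive character modulo $12$. Its Gauss sum gives
\[
R_{2,3}(n)=\xi_{2,3}(n)\e(n/6)t^{n^2/6}=\frac{t^{n^2/6}}{\sqrt{12}}\sum_{k\bmod12}\xi_{2,3}(k+2)\,\e(-kn/12).
\]
Put $P=1\pm6$. Using $R(2\ka-n)=-R(n)$ we find
\[
f_\pm(a)=\frac1{\sqrt{24\ka}}\sum_{k\bmod12}\xi_{2,3}(k+2)\sum_{0<n<2\ka}\e\Big(\frac{Pn^2}{24\ka}+\frac{an}{2\ka}-\frac{kn}{12}\Big).
\]
Van der Corput's estimate gives $f_\pm(a)=O(1)$ uniformly. Also $f_\pm(\ka-a)=f_\pm(a)$, because $R_{2,3}$ is supported on odd integers.

Let $0<a\le\ka/12$ and apply truncated Poisson summation \cite[Lemma 4.7]{Ti} to the inner sum. The stationary points are $n=(\ka k-6a)/P$ with $k\in\Z$ odd, and they are at distance $\gg\ka$ from $0$ and $2\ka$. Each Fresnel integral is thus a complete Gaussian integral or zero, up to $O(1)$. Since $24P$ divides $\ka$, we obtain
\[
f_\pm(a)=c_\pm\,\e\Big(\frac{-3a^2}{2P\ka}\Big)o_\pm(a)+O(\ka^{-1/2}),\qquad o_\pm(a)=\sum_{0<k/P<2}\xi_{2,3}(k+2)\,\e\Big(\frac{ka}{2P}\Big),
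\]
with constants $c_\pm\ne0$. Explicitly,
\[
o_+(a)=-4i\sin\frac{4\pi a}7\cos\frac{\pi a}7,\qquad o_-(a)=4i\sin\frac{2\pi a}5\cos\frac{\pi a}5 .
\]
Moreover,
\[
R_{5,7}(a)+R_{5,7}(\ka-a)=\xi_{5,7}(a)\,\e\Big(\frac{a^2}{140\ka}\Big)\Big(\frac12+\frac i2\cot\frac{\pi a}{35}+\frac1{2i\sin(\pi a/35)}\Big).
\]

Pair $a$ with $\ka-a$ in (\ref{splice}) and insert a smooth cutoff to $a\le\ka/12$. This changes the sum by $O(\ka)$. Lemma~\ref{harm} now applies, with $u=1/\ka$ and $E=\frac1{140}-\frac3{14}+\frac3{10}\ne0$. The function $o_+o_-\xi_{5,7}$ is even, so only the term $\frac12$ in the last bracket contributes to the mean. The sum in (\ref{splice}) is therefore $c'\bar m\,\ka\log\ka+O(\ka)$, where $c'\ne0$ and $\bar m$ is the mean of $o_+o_-\xi_{5,7}$.

Modulo $70$, the function $\xi_{5,7}$ is $1$ at $\pm23$ and $-1$ at $\pm37$. We have $o_+(23)=o_+(37)=o_+(9)$ and $o_-(23)=-o_-(37)=o_-(3)$. Hence $\bar m=\frac4{70}o_+(9)o_-(3)\ne0$. This proves the formula, and Lemma~\ref{obstruct} gives the last assertion.
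\end{proof}

\begin{rem}
Since $\tau_\ka(M\#M')=\tau_\ka(M)\tau_\ka(M')/s_{\rho\rho}$, formula (\ref{HW}) shows that arbitrarily high powers of $\log\ka$ occur. The natural repair of Conjecture~\ref{AEC} is to allow each $W_\theta$ to be a polynomial in $\log\ka$ with Puiseux series as coefficients. Theorem~\ref{graph} proves this for graph manifolds. We do not prove it for other manifolds. Nor do we determine, in rank at least two, which Seifert manifolds with base of odd Euler characteristic have logarithmic terms.
\end{rem}

\appendix
\section{Appendix: Proof of Proposition~\ref{sums}}

We begin with integrals over polytopes, in which $\ka$ is a real variable.

\begin{lem}\label{poly}
Let $P\subset\R^n$ be a compact convex rational polytope, $\varphi$ a smooth function, and $q$ a rational polynomial of degree at most $2$. Then $I(\varphi)=\int_P\varphi\,\e(\ka q)$ has an expansion. Its phases are critical values of $q$ on the affine hulls of faces of $P$, and so are rational. It is pure if the Hessian of $q$ is semidefinite.
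\end{lem}

\begin{proof}
We use induction on $\dim P$, the case of a point being trivial, and we may assume $\dim P=n$. For a smooth vector field $\xi$ the divergence theorem gives
\[
I(\operatorname{div}\xi)+2\pi i\ka\,I(\partial_\xi q)=B(\xi),
\]
where $B(\xi)$ is a sum of integrals over the facets. By induction $B(\xi)$ has an expansion of the required kind.

Suppose that the Hessian is degenerate. Then $\partial_vq$ is a constant $c$ for some vector $v\ne0$. If $c=0$, choose $\psi$ with $\partial_v\psi=\varphi$; then $I(\varphi)=B(\psi v)$. If $c\ne0$, iterate the identity $I(\varphi)=(2\pi ic\ka)^{-1}(B(\varphi v)-I(\partial_v\varphi))$.

Suppose that the Hessian is non-degenerate, and let $z_0$ be the critical point. We may assume $q(z_0)=0$. The partial derivatives of $q$ are coordinates centered at $z_0$, so $\varphi=\varphi(z_0)+\partial_\xi q$ for some $\xi$. Then
\[
I(\varphi)=\varphi(z_0)I(1)+(2\pi i\ka)^{-1}(B(\xi)-I(\operatorname{div}\xi)),
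\]
and by iteration it suffices to treat $I(1)$. The field $\xi=z-z_0$ has $\partial_\xi q=2q$, whence
\[
\frac{d}{d\ka}\big(\ka^{n/2}I(1)\big)=\frac12\ka^{n/2-1}\sum_Fh_F\int_F\e(\ka q).
\]
Here $h_F$ is the signed distance from $z_0$ to the hyperplane of the facet $F$.

Integrate the expansion of the right-hand side term by term. The constant of integration has phase $0=q(z_0)$. A term with nonzero phase has a primitive with an expansion of the same phase and the same degree in $\log\ka$. For phase $0$ this degree rises by at most one. If $q$ is definite and $h_F\ne0$, then $q$ has no zero on the hyperplane of $F$. So phase $0$ does not occur on the right, and no logarithm is created.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sums}]
By a partition of unity we may assume that the walls $\la\alpha,x_j\ra=k$ meeting $\operatorname{supp}\varphi$ have a common point $x_0\in U$, which we may take rational. After changing $\varphi$, the sum takes the form
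\[
Z=\sum_{x\in\ka^{-1}\Lambda,\ \prod\ell_i(x)\ne0}\frac{\varphi(x)\,\e(\ka q(x))}{\ell_1(x)\cdots\ell_m(x)} .
\]
The $\ell_i$ are affine equations of these walls, each repeated sufficiently often and at least once, and scaled to be integral on $\Lambda$. Then $\ka\ell_i(x)\in\Z$.

For an integer $k$, the integral $2\pi i\int_0^1(t-\frac12)\e(kt)\,dt$ equals $1/k$ if $k\ne0$, and $0$ if $k=0$. Put $b(t)=\prod_i(t_i-\frac12)$. Poisson summation gives
\[
Z=(2\pi i\ka)^m\ka^{\dim U}\sum_{\nu\in\Lambda^*}\int_{[0,1]^m}\int_Ub(t)\varphi(x)\,\e(\ka\Phi_\nu)\,dx\,dt,
\qquad\Phi_\nu=q(x)-\nu(x)+\sum_it_i\ell_i(x).
\]
For large $|\nu|$ the gradient of $\Phi_\nu$ in $x$ has size $\gg|\nu|$, so these terms contribute $O(\ka^{-\infty})$ in total. Lemma~\ref{poly} applies to each of the finitely many other terms, and this proves the first assertion.

Suppose that the quadratic part of $q$ is definite. Stationary phase in $x$ \cite[Lemma 7.7.3]{Ho} expands the inner integral, uniformly in $t$, as
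\[
\ka^{-\dim U/2}\,\e(\ka\tilde q(t))\sum_{j\ge0}\ka^{-j}\varphi_j(t),
\]
with smooth $\varphi_j$. The critical value $\tilde q(t)$ is a rational polynomial of degree at most $2$ with semidefinite Hessian. By Lemma~\ref{poly} the expansion is pure.

Finally, suppose that $q$ is affine. Then $\Phi_\nu=\theta+y(t)(x-x_0)$, with $\theta\in\Q$ and an affine map $y$ into $U^*$. The double integral is $\e(\ka\theta)\int\tilde\varphi(\ka y)\,d\mu(y)$, where $\tilde\varphi$ is a Schwartz function and $\mu$ is the push-forward of $b(t)\,dt$ under $y$. This measure is a finite sum of polynomial densities on polytopes. Near $0$ it therefore agrees with a finite sum of homogeneous measures of integer degree. So $\int\tilde\varphi(\ka y)\,d\mu$ is a polynomial in $1/\ka$ up to $O(\ka^{-\infty})$, and the expansion is again pure.
\end{proof}

\end{document}
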